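# The covering gonality of very general Jacobians and abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every curve on the Jacobian of a very general curve of genus $g$ has gonality at least $\lfloor (g+3)/2\rfloor$. This determines the covering gonality of the Jacobian and of the symmetric products of the curve, and answers a question of Bastianelli and Picoco. For a very general abelian variety of dimension $g$, we show that the covering gonality and the degree of irrationality are at least $\frac12g^2-O(g^{3/2})$. The previous bounds were linear. The same method proves a conjecture of Voisin on powers of divisors.

## 1. Introduction

We work over $\mathbb C$, and Chow groups have rational coefficients. The gonality of a curve is that of its normalization. The *covering gonality* $\operatorname{cov.gon}(X)$ is the least gonality of a curve through a general point of $X$. For an abelian variety it is the least gonality of any curve on it. The *degree of irrationality* $\operatorname{irr}(X)$ is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^{\dim X}$. One has $\operatorname{irr}(X)\ge\operatorname{cov.gon}(X)$.

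### Previous results

**Jacobians.** Let $C$ be a very general curve of genus $g\ge 3$. Its Jacobian $JC$ contains no hyperelliptic curve (see Pirola [P] and the references in [BP]). Hence $\operatorname{cov.gon}(JC)=\operatorname{gon}(C)$ for $g=3,4$. Bastianelli and Picoco [BP] ask whether this holds for $g\ge5$. They phrase the question for the symmetric product $C^{(g)}$, which is birational to $JC$. The equality $\operatorname{cov.gon}(C^{(n)})=\operatorname{gon}(C)$ was proved for $n=2$ in [Ba], and for $n=3,4$, under mild hypotheses, in [BP].

**Abelian varieties.** The covering gonality of a very general abelian variety $A$ of dimension $g$ is the subject of [BDELU, Problem 4.3]. After work of Pirola [P] and Alzati–Pirola [AP1], Voisin [V1] proved that it tends to infinity with $g$. Martin [Ma] proved that it exceeds $k$ when $k\geq 3$ and $g\ge 2k-2$. The degree of irrationality is at least $g+1$ for every abelian variety [AP2], and at least $(3g+1)/2$ for a very general one with $g\ge3$ [CMNP]. To my knowledge, no superlinear bound was known for either invariant.

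**Powers of divisors.** Voisin [V2] proved that a divisor class $D$ with $D^2=0$ is torsion, both on a very general abelian variety of dimension at least $4$ and on a very general Jacobian of genus $4$. She expects the same for Jacobians of every genus $g\ge4$. She conjectures that $D^k=0$ forces $D$ to be torsion on a very general abelian variety of dimension $g\ge 2k$.

### New results

**Theorem A.** *Let $g\geq 2$ and $2\le d\le\lfloor (g+3)/2\rfloor$, and let $C$ be a very general $d$-gonal curve of genus $g$. Then*
$$\operatorname{cov.gon}(JC)=\operatorname{cov.gon}(C^{(n)})=d\qquad(1\le n\le g).$$
*For a very general curve of genus $g$, these numbers equal $\lfloor (g+3)/2\rfloor$, and $\operatorname{irr}(JC)\ge 3g/2$.*

**Theorem B.** *Let $A$ be a very general abelian variety of dimension $g\ge2$, with any type of polarization. Then*
$$\operatorname{cov.gon}(A)\ge\frac{g^2-3g+10}{4},\qquad \operatorname{irr}(A)\ge\frac{g^2+g+6}{4},$$
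*and*
$$\operatorname{cov.gon}(A)\ \ge\ 2+\max_{2\le k\le g}\,(k-1)\left\lfloor\frac1k\binom{g-k+1}{2}\right\rfloor\ =\ \frac{g^2}{2}-O(g^{3/2}).$$

For $g=6,10,100$ the covering gonality is therefore at least $7,20,3746$. Martin's theorem gives $5,7,52$. We do not determine the true order of growth.

**Theorem C.** *Let $D$ be a non-torsion divisor class on a very general abelian variety of dimension $g\ge k+\sqrt{2k}$. Then $D^k\ne0$ in $CH^k$. In particular, Voisin's conjecture holds. On a very general Jacobian of genus $g\ge4$, every non-torsion divisor class satisfies $D^2\neq0$.*

All three follow from one statement about individual abelian varieties. We use the following terms.

* $A$ is *Hodge generic* if its Mumford–Tate group is $\mathrm{GSp}_{2g}$. Then $\operatorname{End}(A)=\mathbb Z$.
* $m(A)$ is the least transcendence degree over $\mathbb Q$ of a field of definition of $A$. It is the dimension of the $\overline{\mathbb Q}$-Zariski closure of the moduli point of $A$.
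* A *suborbit* is an irreducible closed subvariety $O\subset A^d$ on which the class $[x_1]+\dots+[x_d]\in CH_0(A)$ is constant. It suffices to check this on a dense open subset of $O$.
* $c_k=kg-\binom k2$ is the number of independent entries in the first $k$ rows of a symmetric $g\times g$ matrix.

**Theorem D.** *Let $A$ be Hodge generic of dimension $g\ge2$, and put $m=m(A)$.*

1. *If $A^d$ contains a suborbit of dimension $e\ge1$, then $m\le 2g+2(d-e)-3$.*
2. *Under the same hypothesis, $d\ge 2+(k-1)\lfloor (m-c_k)/k\rfloor$ for $2\le k\le g$.*
3. *Let $D_1,\dots,D_r\in\operatorname{Pic}^0(A)$ be $\mathbb Z$-linearly independent. If $1\le k\le g$ and $m\ge c_k+kr$, then the monomials of degree $k$ in the $D_i$ are linearly independent in $CH^k(A)$.*

For $e=1$, part 1 reads $m\le 2g+2d-5$. This is the classical number of moduli of $d$-gonal curves, so the bound is attained whenever $2\le d\le g/2+1$. For hyperelliptic curves, compare Naranjo–Pirola [NP].

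### The method

The starting point is Kerr's treatment of exterior products of zero-cycles [K]. He spreads a cycle out over its field of definition and pulls back holomorphic forms, in the tradition of Mumford [Mu]. The form attached to a product is the product of the forms. It is nonzero when the factors have nonzero forms and vary independently [K, §4].

We apply this idea to sums of products, such as $\sum_i([x_i]-[0])^{*2}$. There are two obstacles.

First, the variety itself must vary, and the product principle can then fail [K, Example 3 and Remark 5]. We restrict the spread to the analytic leaves on which $k$ holomorphic one-forms have constant periods. These leaves replace the loci of abelian varieties with a fixed isogeny factor used in [P, AP1, V1, Ma].

Second, the points $x_i$ are algebraically dependent. We show that on the leaves, $\mathbb Z$-linear independence already makes them vary as independently as dimensions allow. This uses Gao's Ax–Schanuel theorem, in the way it is used for the Betti map in [ACZ, G]. A different application of Ax–Schanuel, due to Baldi, appears in [V2].

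## 2. Spreads and their forms

Fix a polarization type $\Delta$ and a fine moduli space $\mathsf A=\Gamma_0\backslash\mathfrak H_g$ of abelian varieties with level structure. The fibre of the universal family over $\tau\in\mathfrak H_g$ is $\mathbb C^g/(\Delta\mathbb Z^g+\tau\mathbb Z^g)$.

A *family* is a smooth irreducible variety $S$ with a morphism $\mu:S\to\mathsf A$. We write $\mathcal A\to S$ for the induced abelian scheme. The family is *Hodge generic* if one fibre is. In that case, so are all fibres outside a countable union of proper analytic subsets.

### Spreading out

Consider $A$, finitely many points and subvarieties of its powers, and finitely many rational equivalences. These data are defined over a finitely generated field $\overline{\mathbb Q}(T)\subset\mathbb C$. As in [K, §2.3], they spread out over $T$, and the original data form the fibre over a $\overline{\mathbb Q}$-generic point $t_0\in T(\mathbb C)$.

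The map $T\to\mathsf A$ has rank $m=m(A)$ at $t_0$. Replace $T$ by a smooth $m$-dimensional subvariety through $t_0$ transverse to the fibre of this map, and shrink it. We may thus assume:

$$\dim T=m,\quad T\to\mathsf A\text{ is an immersion},\quad\text{the fibre over }t_0\text{ is the original data.}\tag{2.1}$$

Apply this to a suborbit $O\subset A^d$ of dimension $e$ and a point $(y_i)\in O$. We obtain sections $y_i$ of $\mathcal A\to T$ and a locally closed subvariety $S$ of the $d$-th fibre power of $\mathcal A$. The map $p:S\to T$ is smooth, with irreducible fibres of dimension $e$. Let $x_1,\dots,x_d$ be the tautological sections over $S$. Then

$$\sum_i[x_i(s)]=\sum_i[y_i(p(s))]\quad\text{in }CH_0(\mathcal A_s)\quad\text{for all }s\in S.\tag{2.2}$$

Indeed, before we cut down $T$, a very general point of $O$ is a $\overline{\mathbb Q}$-generic point of $S$. The rational equivalence at that point spreads over a dense open subset of $S$.

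### Leaves

Let $S$ be any family, with sections $x_1,\dots,x_d$. On a small ball $B\subset S$, choose holomorphic lifts $\tau:B\to\mathfrak H_g$ of $\mu$ and $z_i=(z_{i1},\dots,z_{ig}):B\to\mathbb C^g$ of $x_i$. A *general* point of $B$ means a point outside a proper closed analytic subset.

Fix $k\le g$. Let $\tau^{(k)}:B\to\mathbb C^{c_k}$ record the first $k$ rows of $\tau$. Near a general point $s$, its fibres are submanifolds, which we call *leaves*. The tangent space to the leaf through $s$ is
$$P=\ker \mathrm d\tau^{(k)}_s,\qquad\text{and}\qquad \dim P\ge\dim S-c_k,\quad \ker\mathrm d\mu_s\subset P.$$

Over a leaf $\Sigma$, the first $k$ coordinates of every lattice vector are constant. Hence the differentials of the first $k$ coordinates of $\mathbb C^g$ descend to holomorphic one-forms $\theta_1,\dots,\theta_k$ on the total space $\mathcal A_\Sigma$. Put
$$\ell_i=(\mathrm dz_{i1},\dots,\mathrm dz_{ik}):P\to\mathbb C^k,\qquad \lambda=(\ell_1,\dots,\ell_d):P\to\mathbb C^d\otimes\mathbb C^k.$$
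The map $\ell_i$ does not depend on the lift $z_i$, and it is additive in the section $x_i$.

Let $\Lambda\subset\mathbb C^d$ be the orthogonal complement of $\{a\in\mathbb Z^d:\sum a_ix_i=0\}$ for the standard bilinear form. It is defined over $\mathbb Q$, and its dimension is the rank of the group generated by the $x_i$. By additivity,
$$\lambda(P)\subset\Lambda\otimes\mathbb C^k .$$

For a cycle $\zeta=\sum n_i[x_i]$ with $n_i\in\mathbb Q$, define
$$\omega_k(\zeta)=\sum_i n_i\,\mathrm dz_{i1}\wedge\dots\wedge \mathrm dz_{ik}\big|_P .$$

**Lemma 1.** *If $\zeta_s=0$ in $CH_0(\mathcal A_s)$ for all $s\in S$, then $\omega_k(\zeta)=0$ at a general point of $B$.*

*Proof.* Spread out the rational equivalence at a very general point. After a dominant étale base change, a nonzero multiple of $\zeta$ is a finite sum of cycles $f_*\operatorname{div}(\varphi)$ of the following kind:

* $\mathcal C\to S$ is a smooth projective family of curves, and $f:\mathcal C\to\mathcal A$ is an $S$-morphism;
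* $\varphi:\mathcal C\to\mathbb P^1\times S$ is a finite $S$-morphism whose zeros and poles are supported on disjoint sections.

Restrict to a leaf $\Sigma$, and put $\alpha=f^*(\theta_1\wedge\dots\wedge\theta_k)$ on $\mathcal C_\Sigma$. The trace $\operatorname{Tr}_\varphi\alpha$ is a holomorphic form on $\mathbb P^1\times\Sigma$, so it is pulled back from $\Sigma$. Its restrictions to $\{0\}\times\Sigma$ and $\{\infty\}\times\Sigma$ therefore agree.

Near a section of zeros of multiplicity $h$, choose a fibre coordinate $w$ with $\varphi=w^h$. The pullback of the local trace is the sum of the transforms of $\alpha$ under the $h$ rotations of $w$. So this section contributes $h\,\alpha|_{w=0}$ to the restriction of the trace. The same holds at the poles. Hence $\omega_k(f_*\operatorname{div}\varphi)=0$. ∎

When $\mu$ is constant, Lemma 1 is Mumford's theorem.

## 3. Independence along the leaves

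Let $\mathfrak A^{[r]}\to\mathsf A$ be the $r$-th fibre power of the universal abelian variety. It has a uniformization
$$u:\mathcal X=\mathfrak H_g\times(\mathbb C^g)^r\longrightarrow\mathfrak A^{[r]}=\Gamma\backslash\mathcal X .$$
Here $\Gamma\subset G(\mathbb Q)$, where $G=H^r\rtimes\mathrm{Sp}(H)$ and $H=\mathbb Q^{2g}$. The group $G(\mathbb R)$ acts transitively on $\mathcal X$, by rational formulas.

Zariski closures of subsets of $\mathcal X$ are taken in the affine space with coordinates $(\tau,z)$. An irreducible subvariety $Y\subset\mathfrak A^{[r]}$ is *bi-algebraic* if an irreducible component of $u^{-1}(Y)$ has the same dimension as its Zariski closure. The bi-algebraic subvarieties of a fibre $A^r$ are the translates of abelian subvarieties.

We use the following form of Gao's theorem [G, Theorem 1.1, and §3 for mixed Shimura varieties of Kuga type]. It extends results of Ax [Ax] and Mok–Pila–Tsimerman [MPT].

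**Ax–Schanuel theorem.** *Let $Z\subset\mathcal X$ be an irreducible closed analytic subset, and let $Y'$ be the smallest bi-algebraic subvariety containing $u(Z)$. Then*
$$\dim Z^{\rm Zar}+\dim u(Z)^{\rm Zar}\ \ge\ \dim Z+\dim Y'.\tag{3.1}$$

**Lemma 2.** *Let $Y\subset\mathfrak A^{[r]}$ be bi-algebraic. Suppose that it contains a point $(A;a_1,\dots,a_r)$ with $A$ Hodge generic and the $a_i$ linearly independent over $\mathbb Z$. Then either $Y$ lies in a fibre over $\mathsf A$, or $Y=\mathfrak A^{[r]}$.*

*Proof.* Suppose that $Y$ does not lie in a fibre. Let $\widetilde Y$ be a component of $u^{-1}(Y)$. Let $\Gamma_Y\subset\Gamma$ be the image of $\pi_1(Y^{\rm sm})$, chosen to stabilize $\widetilde Y$, and let $G_Y$ be its Zariski closure. We claim that $G_Y=G$.

The generic Mumford–Tate group over $Y$ is $\mathrm{GSp}_{2g}$. By André's theorem [An, Theorem 1], the connected algebraic monodromy group is normal in the derived group $\mathrm{Sp}(H)$. It is nontrivial, since finite monodromy would make the period map constant. Thus $G_Y$ surjects onto $\mathrm{Sp}(H)$. The kernel is a subrepresentation of $H^r$, so it equals $H\otimes R$ for some subspace $R\subset\mathbb Q^r$.

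Suppose that $R\neq\mathbb Q^r$, and choose $0\ne b\in\mathbb Z^r$ orthogonal to $R$. Consider the homomorphism $G\to H\rtimes\mathrm{Sp}(H)$ defined by $b$. The image of $G_Y$ is isomorphic to $\mathrm{Sp}(H)$. Being reductive, it fixes a point of the affine space $H$.

Let $y=\sum b_ix_i$, where the $x_i$ are the tautological sections over $Y^{\rm sm}$. We have shown that the monodromy cocycle of a logarithm of $y$ is a coboundary over $\mathbb Q$. Hence $ny=\exp\xi$ for some $n\geq1$ and some global holomorphic section $\xi$ of the relative Lie algebra.

For each $j\geq 1$, the section $\exp(\xi/j)$ is algebraic, because it is a section of the finite étale cover $[j]^{-1}(ny)$. So $ny$ is divisible by every integer in the group of sections. The monodromy has no invariants, so this group is finitely generated by the Lang–Néron theorem. Thus $ny=0$ on $Y$, contradicting the independence of the $a_i$. This proves the claim.

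Now let $Q$ be a polynomial vanishing on $\widetilde Y$, and fix $\tilde y\in\widetilde Y$. The rational function $\gamma\mapsto Q(\gamma\tilde y)$ on $G$ vanishes on $\Gamma_Y$, hence on $G(\mathbb R)$. By transitivity, $Q=0$. So $\widetilde Y$ is Zariski dense, and bi-algebraicity gives $Y=\mathfrak A^{[r]}$. ∎

**Proposition 3.** *Let $S$ be a Hodge generic family with sections $x_1,\dots,x_d$. At a general point of $B$, the map*
$$\lambda:P\to\Lambda\otimes\mathbb C^k$$
*is surjective, or its kernel is contained in $\ker \mathrm d\mu$.*

*Proof.* Choose a maximal independent subfamily of the sections. Projection to the corresponding coordinates is an isomorphism on $\Lambda$. We may therefore assume that the sections $x_1,\dots,x_r$ are independent and that $\Lambda=\mathbb C^r$.

They define a morphism $\phi:S\to\mathfrak A^{[r]}$, with lift $\tilde\phi=(\tau,z)$ on $B$. Let $Y$ be the closure of $\phi(S)$. Put $N=c_k+kr$ and
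$$\Phi=\big(\tau^{(k)},\,(z_{ij})_{i\le r,\,j\le k}\big):B\to\mathbb C^N.$$
Thus $\Phi=\Psi\circ\tilde\phi$ for a surjective linear map $\Psi$. Let $\rho$ be the generic rank of $\Phi$. If $\rho=N$, then $\lambda$ is surjective at a general point. Assume that $\rho<N$.

Choose $s\in B$ such that:

* the maps $\Phi$, $\phi$ and $(\Phi,\tau)$ have their generic ranks at $s$;
* the fibre $\mathcal A_s$ is Hodge generic;
* the points $x_i(s)$ are independent.

These conditions exclude only countably many proper analytic subsets.

Let $F$ be the germ at $s$ of the fibre of $\Phi$. Since $\ker \mathrm d\phi\subset\ker \mathrm d\Phi$, the germ $\tilde\phi(F)$ has dimension $\dim Y-\rho$. It lies in an irreducible component $Z$ of $\Psi^{-1}(\Phi(s))\cap u^{-1}(Y)$. By (3.1), the smallest bi-algebraic subvariety $Y'$ containing $u(Z)$ satisfies
$$\dim Y'\le(\dim\mathcal X-N)+\dim Y-(\dim Y-\rho)<\dim\mathcal X.$$

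Since $\phi(s)\in Y'$, Lemma 2 shows that $Y'$ lies in a fibre. Hence $\mu$ is constant on $F$. It follows that $\Phi$ and $(\Phi,\tau)$ have the same generic rank. At a general point we therefore have $\ker\lambda=\ker \mathrm d\Phi\subset\ker \mathrm d\mu$. ∎

## 4. Two-forms: proof of Theorem D(1)

In this section $k=2$. On $\mathbb C^d\otimes\mathbb C^2$ consider the alternating form
$$\sigma(v,w)=\sum_i(v_{i1}w_{i2}-v_{i2}w_{i1}).$$
If $\Lambda\subset\mathbb C^d$ is defined over $\mathbb Q$, then the standard bilinear form is positive definite on $\Lambda\cap\mathbb R^d$. Consequently

$$\sigma\text{ is nondegenerate on }\Lambda\otimes\mathbb C^2.\tag{4.1}$$

**Lemma 4.** *Let $A$ be Hodge generic and let $O\subset A^d$ be a suborbit. Let $\psi:\mathbb C^d\otimes\mathbb C^g\to\mathbb C^d\otimes\mathbb C^2$ be the coordinate projection. Then $\psi$ has discrete fibres on the preimage $\widetilde O$ of $O$. In particular, $\psi$ is injective on the tangent space at a general point of $O$.*

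*Proof.* Suppose that a fibre has an irreducible component $Z$ of positive dimension. Let $Y\subset O$ be the Zariski closure of its image. Since $\operatorname{End}(A)=\mathbb Z$, the smallest translate of an abelian subvariety containing $Y$ has tangent space $\Lambda'\otimes\mathbb C^g$, with $\Lambda'$ defined over $\mathbb Q$. Put $r'=\dim\Lambda'\ge1$.

The set $Z$ lies in a translate of $(\Lambda'\otimes\mathbb C^g)\cap\ker\psi$, so $\dim Z^{\rm Zar}\le(g-2)r'$. By (3.1),
$$\dim Z\le\dim Y-2r'.$$

Now $Z$ is also a component of a fibre of $\psi$ on the preimage of $Y$. By semicontinuity of fibre dimension, $\psi$ has rank at least $2r'$ on the tangent space at some smooth point of $Y$. It then maps that tangent space onto $\Lambda'\otimes\mathbb C^2$. By (4.1), the form $\psi^*\sigma$ is nonzero on $Y$. Since $Y$ is a suborbit, this contradicts Lemma 1 for the constant family over $Y^{\rm sm}$. ∎

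*Proof of Theorem D(1).* The sum $\sum x_i\in A$ is constant on the suborbit $O$. After translating all coordinates by one point of $A$, we may assume that it is zero.

Take a spread $p:S\to T$ satisfying (2.1) and (2.2). Then $\dim S=m+e$, and $\dim\Lambda\le d-1$ because $\sum x_i=0$. At a general point of a ball in $S$, put
$$V=\ker \mathrm dp=\ker \mathrm d\mu\subset P.$$
This space has dimension $e$. By Lemma 4, applied to a Hodge generic fibre meeting the ball, $\lambda$ is injective on $V$.

By (2.2) and Lemma 1, we have $\lambda^*\sigma=\omega_2(\sum[y_i\circ p])$. The right side is pulled back from $T$, so
$$\sigma(\lambda V,\lambda P)=0.\tag{4.2}$$

Since $\lambda V\ne0$, (4.1) and (4.2) show that $\lambda$ is not onto $\Lambda\otimes\mathbb C^2$. Proposition 3 gives $\ker\lambda\subset V$. Hence $\lambda$ is injective on all of $P$.

The dimensions of two orthogonal subspaces of a symplectic space add up to at most the dimension of the space. Since $c_2=2g-1$, we obtain
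$$\big(m+e-(2g-1)\big)+e\ \le\ \dim P+\dim V\ \le\ 2\dim\Lambda\ \le\ 2(d-1).$$
This is the required inequality. ∎

## 5. Higher forms: proof of Theorem D(2)

The next lemma is a variant of the Cayley–Bacharach bound in [BP, Theorem 2.5]. We deduce it from Rado's theorem [R]: finitely many subspaces $U_i$ of a vector space have linearly independent representatives $\xi_i\in U_i$ if and only if $\dim\sum_{i\in J}U_i\ge|J|$ for every set of indices $J$.

**Lemma 5.** *Let $(E_i)_{i\in I}$ be a nonempty finite family of $h$-dimensional subspaces of a vector space, and let $\beta_i$ generate $\bigwedge^hE_i$. Suppose that $\sum_{i\in I}\beta_i=0$ and that no proper nonempty subsum vanishes. Then*
$$\dim\sum_{i\in I}E_i\le h+|I|-2.$$

*Proof.* Write $E_J=\sum_{i\in J}E_i$. Let $J\subset I$ be nonempty and proper. We claim that there is a nonempty $J'\subset I\setminus J$ with
$$\dim E_{J\cup J'}\le\dim E_J+|J'|-1.$$

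Otherwise Rado's theorem gives vectors $\xi_i\in E_i$, for $i\notin J$, that are independent modulo $E_J$. Their wedge product annihilates every $\beta_i$ with $i\notin J$. It does not annihilate the nonzero element $\sum_{i\in J}\beta_i$ of $\bigwedge^hE_J$. This contradicts $\sum_{i\in I}\beta_i=0$.

Start with a singleton $J$, and enlarge it by the claim until it equals $I$. At least one step is needed, so $\dim E_I\le h+(|I|-1)-1$. ∎

*Proof of Theorem D(2).* Replace $O$ by a curve in it, and discard the coordinates that are constant on this curve. This can only decrease $d$. Take a spread $S\to T$ as in §2, with each $x_i$ nonconstant on the fibres.

**Step 1: add translations.** Let $S'=S\times_T\mathcal A$, and let $a$ be the tautological section given by the second factor. We apply §§2–3 to the Hodge generic family $S'$ and the sections $x_i'=x_i+a$. From now on, $P$ and $\ell_i$ refer to these data.

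Use local coordinates $(s,w)$ on $S'$, where $w\in\mathbb C^g$ lifts $a$. Let $v$ be a nonzero vector tangent to the fibre of $S\to T$, with $\mathrm dw(v)=0$. Put $n=m-c_k$. Then
$$\dim P\ge n+1+g,\qquad \ker \mathrm d\mu=\langle v,\partial_{w_1},\dots,\partial_{w_g}\rangle.$$
For $j\le k$ we have $\ell_i(\partial_{w_j})=\epsilon_j$, the $j$-th basis vector of $\mathbb C^k$. In particular, each $\ell_i$ is surjective.

Write $v_i=\ell_i(v)$. A nonzero holomorphic one-form on a simple abelian variety does not vanish identically on any curve. So at a general point the first coordinate $v_{i1}$ is nonzero for every $i$. Fix such a point at which Proposition 3 also holds for every subfamily of the $x'_i$.

**Step 2: an upper bound for a span.** The cycles $\sum[x_i+a]$ and $\sum[y_i+a]$ are rationally equivalent, and the sections $y_i+a$ are constant in the direction $v$. By Lemma 1,
$$\sum_i\beta_i=0,\qquad\text{where }\beta_i=\iota_v(\ell_i^*\det)\in\textstyle\bigwedge^{k-1}P^*.$$
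Each $\beta_i$ generates $\bigwedge^{k-1}E_i$, where $E_i=\ell_i^*(v_i^\perp)\subset P^*$ has dimension $k-1$.

Choose a minimal nonempty set $I$ with $\sum_{i\in I}\beta_i=0$. By Lemma 5,
$$\dim\sum_{i\in I}E_i\le (k-1)+d-2.\tag{5.1}$$

**Step 3: a map that is not surjective.** For $J\subset I$, write $\ell_J=(\ell_i)_{i\in J}:P\to(\mathbb C^k)^J$. Let $J_0\subset I$ index a maximal independent subfamily of $(x'_i)_{i\in I}$. We claim that $\ell_{J_0}$ is not surjective.

Otherwise $\ell_I(P)=\Lambda_I\otimes\mathbb C^k$, with $\Lambda_I\subset\mathbb C^I$ defined over $\mathbb Q$. The space $\Lambda_I$ contains $(v_{i1})_{i\in I}$, hence also its complex conjugate. So some $v'\in P$ satisfies $\ell_i(v')=\overline{v_{i1}}\,\epsilon_2$ for all $i\in I$. Then
$$0=\sum_{i\in I}\beta_i(v',\partial_{w_3},\dots,\partial_{w_k})=\sum_{i\in I}|v_{i1}|^2,$$
which is a contradiction.

**Step 4: a lower bound for the span.** Choose $J\subset J_0$ minimal such that $\ell_J$ is not surjective, and write $|J|=q+1$. By Proposition 3, $\ker\ell_J\subset\ker \mathrm d\mu$. This kernel meets $\langle\partial_{w_1},\dots,\partial_{w_k}\rangle$ trivially, so it has dimension at most $1+g-k$. Therefore
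$$n+k\le\operatorname{rank}\ell_J<(q+1)k,$$
which gives $q\ge\lfloor n/k\rfloor+1$.

By minimality, any $q$ of the maps $\ell_i$ with $i\in J$ are jointly surjective. The corresponding spaces $E_i$ are then in direct sum. By (5.1), $q(k-1)\le(k-1)+d-2$. Hence
$$d\ge2+(k-1)(q-1)\ge 2+(k-1)\lfloor n/k\rfloor.\qquad∎$$

## 6. Products of divisors: proof of Theorem D(3)

Let $a_i\in\widehat A$ be the point corresponding to $D_i$. The dual $\widehat A$ is isogenous to $A$, so it is Hodge generic and $m(\widehat A)=m$. The Fourier transform $CH^*(\widehat A)\to CH^*(A)$ is an isomorphism, and it sends the class of a point to the exponential of the corresponding divisor class [Be].

Suppose that $Q(D_1,\dots,D_r)=0$, where $Q\in\mathbb Q[X_1,\dots,X_r]$ is homogeneous of degree $k$. Write $Q$ as a finite sum
$$Q=\sum_\nu n_\nu(\nu\cdot X)^k,\qquad \nu\in\mathbb Z^r,\ n_\nu\in\mathbb Q.$$
Choose $b_0,\dots,b_g\in\mathbb Q$ with $\sum_jb_jj^l=\delta_{kl}$ for $0\le l\le g$. The zero-cycle
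$$\zeta=\sum_{\nu,j}n_\nu b_j\,[\,j(\nu\cdot a)\,]$$
has Fourier transform $Q(D_1,\dots,D_r)/k!=0$. Hence $\zeta=0$ in $CH_0(\widehat A)$.

Spread out $\widehat A$, the points $a_i$ and this rational equivalence as in (2.1). The sections $a_i$ are independent, and $\ker \mathrm d\mu=0$. By Proposition 3, at a general point the map $\lambda:P\to\mathbb C^r\otimes\mathbb C^k$ is surjective or injective. Since $\dim P\ge m-c_k\ge kr$, it is surjective in either case.

Given $\xi\in\mathbb C^r$, choose $v_1,\dots,v_k\in P$ with $\lambda(v_l)=\xi\otimes\epsilon_l$. Lemma 1 gives
$$0=\omega_k(\zeta)(v_1,\dots,v_k)=\sum_{\nu,j}n_\nu b_j\,j^k(\nu\cdot\xi)^k=Q(\xi).$$
Thus $Q=0$. ∎

## 7. Proofs of Theorems A, B and C

A curve of gonality $d$ on $A$ gives a nonconstant map $\mathbb P^1\to\operatorname{Sym}^dA$, hence a suborbit of dimension $1$ in $A^d$. The fibres of a dominant rational map $A\dashrightarrow\mathbb P^g$ of degree $d$ give a suborbit of dimension $g$. For Hodge generic $A$, Theorem D(1) therefore yields
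$$\operatorname{cov.gon}(A)\ge\frac{m(A)-2g+5}{2},\qquad\operatorname{irr}(A)\ge\frac{m(A)+3}{2}.\tag{7.1}$$

A very general point of an irreducible subvariety $M$ of the moduli space satisfies $m(A)\ge\dim M$. Indeed, it avoids the countably many $\overline{\mathbb Q}$-subvarieties of smaller dimension.

*Proof of Theorem A.* The locus of curves of gonality at most $d$ is irreducible of dimension $\min(3g-3,\,2g+2d-5)$ [ACG, Chapter XXI]. In our range of $d$, this dimension is at least $2g+2d-6$.

The locus contains the hyperelliptic curves, whose monodromy is Zariski dense in $\mathrm{Sp}_{2g}$ [AC]. So $JC$ is Hodge generic. By Torelli's theorem, $m(JC)\ge2g+2d-6$. Now (7.1) gives $\operatorname{cov.gon}(JC)\ge d-\frac12$. The curve $C\subset JC$ shows that $\operatorname{cov.gon}(JC)=d$.

For $n\le g$, the Abel–Jacobi map $C^{(n)}\to JC$ is birational onto its image. Hence $\operatorname{cov.gon}(C^{(n)})\ge d$. The curves $C+p_1+\dots+p_{n-1}$ give equality.

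For a very general curve, $m(JC)=3g-3$, and (7.1) gives $\operatorname{irr}(JC)\ge3g/2$. ∎

*Proof of Theorem B.* Here $A$ is Hodge generic and $m=\binom{g+1}2$, so $m-c_k=\binom{g-k+1}2$. Apply (7.1) and Theorem D(2). Taking $k=\lceil\sqrt g\,\rceil$ gives the asymptotic estimate. ∎

*Proof of Theorem C.* In both cases the Picard number is one. If $D\notin\operatorname{Pic}^0$, then $D$ or $-D$ is ample and the claim is clear. Otherwise apply Theorem D(3) with $r=1$.

For a very general abelian variety, the hypothesis is $\binom{g-k+1}2\ge k$. It holds when $g\ge k+\sqrt{2k}$, and also when $g\ge2k$. For a very general Jacobian and $k=2$, the hypothesis is $3g-3\ge2g+1$, that is, $g\ge4$. ∎
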